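\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Ar}{\mathfrak{a}}
\newcommand{\Br}{\mathfrak{b}}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\Ny}{\mathcal{N}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmq}{Remark}[section]
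\begin{document}
\title{Integral and torsion \textsc{Sen} theory on regular schemes,\\ through an extension of the \textsc{Ax-Sen-Tate} theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
Let $p$ be a prime and $K$ a complete discretely valued extension of $\Q_p$ with perfect residue field. We write $\pi$ for a uniformizer, $C$ for the completion of an algebraic closure, $G$ for the absolute Galois group, and $v$ for the valuation with $v(p)=1$. For $m\geq0$, put
$$K_m=K(\pi^{1/p^m}),\qquad \theta_m=\frac{1}{p^m(p-1)}.$$
The \textsc{Ax-Sen-Tate} theorem (\cite{ax}, \cite{tate}) is the equality $C^G=K$. Its sharp quantitative form is the following.

\begin{theo}[\textsc{Le Borgne}, \cite{lb}]\label{LB}
Let $x\in C$ and let $A$ be a real number. One has $v(\sigma x-x)\geq A$ for all $\sigma\in G$ if and only if each $K_m$ contains an element $y_m$ with $v(x-y_m)\geq A-\theta_m$.
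\end{theo}

The paper \cite{lb} closes with the suggestion that a version for $GL_r$ should lead to a form of \textsc{Sen}'s theory \cite{sen} for torsion representations. We construct such a theory, for lattices and for torsion coefficients. It is governed by the same constants $\theta_m$, and it holds over every regular scheme.

Throughout, $X$ is a separated noetherian $p$-adic formal scheme which is \emph{regular} and flat over $\Z_p$. Nothing is assumed about its special fibre or its residue fields. We equip the generic fibre $X_\eta$ with the v-topology and its sheaf $\Or^+$. Vector bundles over $\Or^+$ are the integral generalized representations of \textsc{Faltings}. For $X=\Spf\Or_K$, they play the role of semilinear representations of $G$ on free $\Or_C$-modules. We say that a bundle $V$ is \emph{trivial modulo $p^a$} if $V/p^aV$ is free over $\Or^+/p^a$. The word \emph{locally} always refers to the Zariski topology of $X$.

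A general $X$ has no Kummer tower. In its place we use the tower
$$B_0\xrightarrow{\ \varphi\ }B_1\xrightarrow{\ \varphi\ }B_2\longrightarrow\cdots,\qquad B_m=\Delta/\varphi^m(I),$$
where $\Delta$ is the prismatic structure sheaf of $X$ and $I$ its Hodge--Tate ideal. On the Breuil--Kisin prism of $\Or_K$, the value of $B_m$ is $\Or_{K_m}$. We call a vector bundle over $B_m$ a \emph{crystal of level $m$}, so that level $0$ gives the Hodge--Tate crystals. Each crystal $E$ has a realization $V(E)$, which is a vector bundle over $\Or^+$. Our main result is the following.

\begin{theo}[Theorem \ref{sen}]\label{main}
Let $m\geq0$. The functor $E\mapsto V(E)$ is fully faithful on crystals of level $m$. If a bundle $V$ is locally trivial modulo $p^a$ for some $a>p\theta_m$, it is the realization of a crystal of level $m$ which is locally trivial modulo $(p,I)$. Conversely, the realization of such a crystal is locally trivial modulo $p^a$ for every $a<p\theta_m$.

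As $m$ varies, the realizations of crystals are exactly the bundles which are locally trivial modulo $p^a$ for some $a>0$.
\end{theo}

Here $p$ is not inverted, $X$ is not replaced by a ramified cover, and the constants depend neither on $X$ nor on the rank. The inequality $a>p\theta_m$ cannot be relaxed (Proposition \ref{optimal}). For torsion representations, the loss of precision is also universal.

\begin{theo}[Theorem \ref{torsion}]
Suppose that $X$ is affine. Let $V$ be a vector bundle over $\Or^+/p^M$ which is trivial modulo $p^a$, where $p\theta_m<a\leq M$. For every integer $N$ with $1\leq N<M-2\theta_m$, the bundle $V/p^N$ is the realization of a vector bundle over $B_m/p^N$.
\end{theo}

Morphisms and cohomology are controlled by an inequality of \textsc{Ax-Sen-Tate} type, valid in every degree.

\begin{theo}[Theorem \ref{ast}]
Let $E$ be a crystal of level $m$ and $V=V(E)$. The image of $H^i(E)$ in $H^i(X_\eta,V)$ contains the image of $H^i(X_\eta,p^\alpha V)$ if $\alpha>i\theta_m$. When $X$ is affine, it is contained in that image if $0\leq\alpha<i\theta_m$.
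\end{theo}

For smooth or toroidal models, small generalized representations were studied by \textsc{Faltings} \cite{fal} and by \textsc{Abbes}, \textsc{Gros} and \textsc{Tsuji} \cite{agt}. Their relation with crystals on smooth models is the subject of work of \textsc{Morrow} and \textsc{Tsuji} \cite{mt}, where descent along Frobenius already appears, and of \textsc{Min} and \textsc{Wang} \cite{mw}. \textsc{Ansch\"utz}, \textsc{Heuer} and \textsc{Le Bras} \cite{ahl} prove derived full faithfulness up to isogeny, for $X$ smooth over $\Or_K$ or over a perfectoid ring; see also \cite{bl} and \cite{gmw} for $\Z_p$ and $\Or_K$. For smooth schemes over $\Or_C$, the exponent $i/(p-1)$ comes from the theorem of \textsc{Bhatt}, \textsc{Morrow} and \textsc{Scholze} \cite[\S8]{bms1}. These results rest on computations in explicit towers. To our knowledge, no integral or torsion description of generalized representations was available for an arbitrary regular model.

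We replace such computations by the theorem of \textsc{Bhatt} and \textsc{Mathew} \cite{bm} that regular rings are $F$-smooth. The first part extends that theorem to crystals and iterates it. The step from level $n-1$ to level $n$ costs a factor $p^{1/p^n}$, and $\theta_m$ is the sum of the $p^{-n}$ for $n>m$. A single step over $\Z_p$ is studied in \cite[\S3.6]{bl}, and iterates of the relative Frobenius are studied by \textsc{Andriopoulos} \cite{and}. In the second part we move non-abelian cocycles down the tower, one level at a time.

\section{The \textsc{Ax-Sen-Tate} inequality on a regular scheme.}
We begin with the facts from prismatic theory that we need. We then compare two consecutive levels of the tower, and finally pass to the generic fibre.

\subsection{Prismatic preliminaries.}
Let $\Ss$ be the category of quasiregular semiperfectoid rings $S$ equipped with a quasisyntomic map $\Spf S\to X$ (\cite[\S4]{bms2}). These rings are $p$-torsion free. Each has an initial prism $(\Delta_S,I)$. We write $\Db=\Delta/I$, and $\Ny^j=\{x\in\Delta:\varphi(x)\in I^j\}$ for the Nygaard filtration. The following facts are found in \cite[\S7 and \S12]{bs}, \cite[\S2]{bl} and \cite[\S2.1]{bm}.
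\begin{enumerate}[(a)]
\item The ring $\Db_S$ is $p$-completely flat over $S$. Frobenius embeds $\gr^j\Ny$ in $I^j/I^{j+1}$ and identifies $\Delta_S/\Ny^1$ with $S$. A map from a perfectoid ring to $S$ provides an element $\xi\in\Ny^1$ such that $I=(\varphi(\xi))$ and $\varphi(\xi)=\xi^p+pu$, with $u$ a unit. The presheaves $\Ny^j$ and $I^j$ are quasisyntomic sheaves without higher cohomology on objects of $\Ss$.
\item There is an invertible $\Delta$-module $\Delta\{1\}$ with $\Db\{1\}=I/I^2$ and $\varphi^*\Delta\{1\}=I^{-1}\Delta\{1\}$. Modulo $p$, the functor $\varphi^*$ raises line bundles to the $p$-th power, so $I/p\simeq\Delta\{1-p\}/p$.
\item If $S\to S'$ is a quasisyntomic map in $\Ss$, then $L_{S'/S}[-1]/p$ is a flat $S'/p$-module. The Hodge--Tate comparison over the prism $\Delta_S$ gives $\Db_{S'}/p$ a functorial, increasing, exhaustive filtration with graded pieces
$$\Gamma^l\big(L_{S'/S}[-1]/p\big)\otimes_{S/p}\Db_S\{-l\}/p\qquad(l\geq0).$$
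In particular, $S\mapsto\Db_S/p$ sends covers to faithfully flat maps and preserves their \v Cech nerves.
\item The $p$-adic completion $B_\infty(S)$ of $\varinjlim_\varphi B_m(S)$ is the universal perfectoid $S$-algebra.
\end{enumerate}

Fix a cover $S^0\in\Ss$ of $X$, with \v Cech nerve $S^\bullet$. For a presheaf of complexes $F$, put $\RG(F)=\Tot F(S^\bullet)$ and let $H^i(F)$ be its cohomology. Consider the complexes, placed in degrees $0$ and $1$,
$$\Kc^j=\big[\Ny^j\xrightarrow{\varphi}I^j\big],\qquad \Qc^j=\Kc^j/\Kc^{j+1}=\big[\gr^j\Ny\to I^j/I^{j+1}\big].$$
We let $\Delta$ act on $I^j$ through $\varphi$. Then $\Kc^j$ is $\Delta$-linear and $\Qc^j(S)$ is $S$-linear.

\begin{thm}[{\textsc{Bhatt-Mathew}, \cite[Definition 1.7 and \S4]{bm}}]\label{bm}
Suppose that $X=\Spf R$.
\begin{enumerate}[(i)]
\item For every $R/p$-module $P$, one has $\RG(\Qc^j)\otimes^L_RP\in D^{\geq j+2}$. In particular $\RG(\Qc^j)\in D^{\geq j+2}$.
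\item For every $n\in\Z$, one has $R\varprojlim_j\RG(\Ny^j\otimes_\Delta\Delta\{n\})=0$.
\end{enumerate}
\end{thm}

For affine $X$ one also has $\RG(\gr^j\Ny)\in D^{\leq j}$, by \cite[Remark 5.5.8]{bl}. This is needed only for assertion (ii) of Theorem \ref{ast}.

\subsection{Study of the tower $(B_m)$.}
Let $\Ar_m=(p,I)B_m$, so that $B_m/\Ar_m=\Db/p$. Let $\Ny^j_m$ be the image of $\Ny^j$ in $B_m$.

\begin{lem}\label{tower}
The ring $B_m$ is $p$-complete and $p$-torsion free, and the ideal $\Ar_m$ is invertible. One has $\Ar_0=pB_0$ and $\Ar_m=IB_m$ for $m\geq1$. Moreover,
$$\Ar_m^{p^m}=pB_m,\qquad\varphi(\Ar_m)B_{m+1}=\Ar_{m+1}^p,\qquad\Ar_m\subset\Ny^p_m,$$
$$\Ny^j\otimes^L_\Delta B_m=\Ny^j_m,\qquad S\otimes^L_{\Delta_S}B_m(S)=S/p.$$
\end{lem}
\begin{proof}
By induction, $\varphi^n(\xi)=\xi^{p^n}+pu_n$ for $n\geq1$, with $u_n$ a unit. The sequence $(\varphi(\xi),p)$ is regular by (a). Since $\Delta$ is complete, $(\varphi^{m+1}(\xi),p)$ is regular too. This gives the first assertion. In $B_m$, the element $p$ is a unit times $\xi^{p^{m+1}}$. If $m\geq1$, it follows that $\varphi(\xi)$ is a unit times $\xi^p$. Hence $\Ar_m=\xi^pB_m$ for all $m$, which gives the assertions on $\Ar_m$. Finally, $\varphi^{m+1}(\xi)$ acts on each $\gr^l\Ny$ as $p$ times a unit, and these modules are $p$-torsion free by (a). This gives the last two equalities.
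\end{proof}

\begin{defi}
A \emph{crystal of level $m$} is a family of finite projective $B_m(S)$-modules $E(S)$, for $S\in\Ss$, compatible with base change. A crystal of level $m$ \emph{modulo $p^N$} is defined in the same way over $B_m/p^N$. We put $\tau=0$ in the first case and $\tau=1$ in the second.
\end{defi}

By (c) and flat descent, a crystal is the same as a descent datum on $S^\bullet$. For $m\leq n\leq\infty$, let $E_n=E\otimes_{B_m}B_n$. For $\alpha\in p^{-n}\Z$, let
$$p^\alpha B_n=\Ar_n^{\alpha p^n},\qquad p^\alpha E_n=p^\alpha B_n\otimes_{B_n}E_n.$$
By Lemma \ref{tower}, this notation is compatible with the transition maps. It therefore extends to $n=\infty$ and $\alpha\in\Z[1/p]$.

The next proposition is the source of all our estimates.

\begin{prop}\label{step}
Let $F$ be a crystal of level $m$, possibly modulo $p^N$, and let $j\geq0$. The fibre of
$$\varphi:\RG(\Ny^j_m\otimes F)\longrightarrow\RG(\Ar_{m+1}^j\otimes F_{m+1})$$
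lies in $D^{\geq j+2-\tau}$.
\end{prop}
\begin{proof}
By (a), both sides are independent of the cover and satisfy Zariski descent. So we may assume that $X=\Spf R$. For a presheaf of $\Delta$-modules $H$, put $T_j(H)=\RG(\Kc^j\otimes^L_\Delta H)$. By Lemma \ref{tower}, the fibre in the statement is $T_j(F)$. We first prove the weaker bound $T_j(F)\in D^{\geq j}$ by reduction to the twists $\Delta\{n\}$, and then improve it.

\emph{Twists.} The presheaf $\Delta\{n\}/\Ny^1\Delta\{n\}$ descends to an invertible $R$-module. The cone of $T_{j+1}(\Delta\{n\})\to T_j(\Delta\{n\})$ is the tensor product of this module with $\RG(\Qc^j)$, so it lies in $D^{\geq j+2}$. Moreover $R\varprojlim_jT_j(\Delta\{n\})=0$, by Theorem \ref{bm} (ii) and $I$-adic completeness. Hence $T_j(\Delta\{n\})\in D^{\geq j+2}$ and $T_j(\Delta\{n\}/p)\in D^{\geq j+1}$. By (b) there is an exact sequence
$$0\to\Delta\{n+1-p\}/p\to\Delta\{n\}/p\to\Db\{n\}/p\to0.$$
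Therefore $T_j(\Db\{n\}/p)\in D^{\geq j}$.

\emph{The weaker bound.} When $H$ is flat over $\Db/p$, the complex $\Kc^j\otimes^L_\Delta H$ lies in degrees $\geq-2$. So $T_j$ commutes with filtered colimits of such presheaves. By Lazard's theorem, $T_j(P\otimes_{R/p}\Db\{n\}/p)\in D^{\geq j}$ for every flat $R/p$-module $P$.

For $k\geq0$, define a presheaf by $\Cc^k(S)=\Db_{S^k\widehat\otimes_RS}/p$. By (c), it has an exhaustive increasing filtration with graded pieces
$$\Gamma^l\big(L_{S^k/R}[-1]/p\big)\otimes_{R/p}\Db\{-l\}/p.$$
The first factor is flat over $R/p$, so $T_j(\Cc^k)\in D^{\geq j}$.

Let $H$ be a crystal of level $0$ modulo $p$. The crystal property gives
$$H(S)\otimes_{\Db_S/p}\Cc^k(S)=H(S^k\widehat\otimes_RS)=H(S^k)\otimes_{\Db_{S^k}/p}\Cc^k(S).$$
Since $H(S^k)$ is finite projective, the presheaf of $\Delta$-modules $H\otimes\Cc^k$ is a direct summand of a finite sum of copies of $\Cc^k$. By (c), $\Cc^\bullet(S)$ is the \v Cech nerve of a faithfully flat $\Db_S/p$-algebra. Flat descent now gives
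$$T_j(H)=\Tot T_j(H\otimes\Cc^\bullet)\in D^{\geq j}.$$
The graded pieces of the $\Ar_m$-adic filtration of $F$ are crystals of this kind. The filtration is finite if $\tau=1$. If $\tau=0$, it is finite on $F/p$, and $T_j(F)$ is derived $p$-complete. In both cases $T_j(F)\in D^{\geq j}$ for all $j$.

\emph{The sharp bound.} By Lemma \ref{tower} and flat descent, $F/\Ny^1_mF$ is the pullback of a vector bundle $\bar F$ on $R/p$. The cohomology of $S\otimes^L_{\Delta_S}F(S)$ consists of $\bar F\otimes_RS$ in degree $0$ and, if $\tau=1$, of a second copy in degree $-1$. Now $\bar F$ is a perfect complex over $R$. So the cone of $T_{l+1}(F)\to T_l(F)$ is $\RG(\Qc^l)\otimes^L_R\bar F$ if $\tau=0$, and is an extension of this complex by its shift $[1]$ if $\tau=1$. By Theorem \ref{bm} (i), the cone lies in $D^{\geq l+2-\tau}$. Apply this for $l=j$ and $l=j+1$. As $T_{j+2}(F)\in D^{\geq j+2}$, the proposition follows.
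\end{proof}

\subsection{Passage to the generic fibre.}
By (d), the generic fibre of $\Spf S^k$ is represented, as a v-sheaf, by an affinoid perfectoid space $Y^k$ with ring of functions $B_\infty(S^k)[1/p]$. The $Y^k$ form the \v Cech nerve of a v-cover of $X_\eta$. The map
\begin{equation}\label{almost}
B_\infty(S^k)\longrightarrow\RG(Y^k,\Or^+)
\end{equation}
is an almost isomorphism: the cohomology of its cone is killed by $p^\varepsilon B_\infty(S^k)$ for every $\varepsilon>0$ (\cite[Lemma 3.21]{bms1}, \cite[Proposition 8.8]{sch}). For rational $\alpha$, we write $p^\alpha\Or^+$ for the sheaf of functions bounded by $|p|^\alpha$.

The \emph{realization} $V(E)$ of a crystal is obtained by descent from the $E_\infty(S^k)\otimes\Or^+$. We put $p^\alpha V(E)=p^\alpha\Or^+\otimes V(E)$. Tensoring (\ref{almost}) with $\varinjlim_{\beta>\alpha}p^\beta E_\infty(S^k)$ and totalizing, we obtain
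\begin{equation}\label{generic}
\varinjlim_{\beta>\alpha}H^i(p^\beta E_\infty)\ \simeq\ \varinjlim_{\beta>\alpha}H^i(X_\eta,p^\beta V(E)).
\end{equation}

For a fixed level $m$ and for $n\geq m$, we put
$$\gamma_n=\theta_m-\theta_n=p^{-m-1}+\dots+p^{-n}.$$

\begin{prop}\label{iterate}
Let $E$ be a crystal of level $m$, possibly modulo $p^N$, and let $m\leq n<\infty$.
\begin{enumerate}[(i)]
\item The image of $H^i(E)$ in $H^i(E_n)$ contains the image of $H^i(p^{(i+\tau)\gamma_n}E_n)$.
\item If $X$ is affine, it is contained in the image of $H^i(p^{i\gamma_n}E_n)$.
\item Let $j=\max(i+\tau-1,0)$, let $\varepsilon\geq0$ lie in $p^{-n}\Z$, and let $s\geq j\theta_m+\varepsilon$ be an integer. Then $p^s$ kills the kernel of $H^i(E)\to H^i(p^{-\varepsilon}E_n)$.
\item For $\alpha\in\Z[1/p]$, one has $H^i(p^\alpha E_\infty)=\varinjlim_lH^i(p^\alpha E_l)$.
\end{enumerate}
\end{prop}
\begin{proof}
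Given $j\geq0$, put $P_l=p^{j\gamma_l}E_l$ and $P'_l=\Ny^j_l\otimes P_l$. Then $P_m=E$ and $P_{l+1}=\Ar_{l+1}^j\otimes\varphi^*P_l$. We obtain maps
$$H^i(P_l)\longleftarrow H^i(P'_l)\xrightarrow{\ \varphi\ }H^i(P_{l+1}),$$
compatible with $H^i(E_l)\to H^i(E_{l+1})$. By Proposition \ref{step}, the right arrow is bijective if $i+\tau\leq j$, and injective if $i+\tau\leq j+1$.

(i) Take $j=i+\tau$ and follow the diagram from right to left, from level $n$ to level $m$.

(ii) Take $j=i$. The cone of $\RG(P'_l)\to\RG(P_l)$ is a successive extension of the complexes $\RG(\gr^k\Ny)\otimes^L_R\bar P_l$ for $k<i$, together with their shifts $[1]$ if $\tau=1$. It lies in $D^{\leq i-1}$. So the left arrow is surjective, and we can follow the diagram from left to right.

(iii) We have $p^sB_l=\Ar_l^b\cdot p^{j\gamma_l}B_l$, where $b=(s-j\gamma_l)p^l\geq j/(p-1)$. By Lemma \ref{tower}, $\Ar_l^b\subset\Ny_l^{pb}\subset\Ny^j_l$. Multiplication by $p^s$ therefore factors through a map $E_l\to P'_l$. Let $x$ be in the kernel. These maps give classes $x'_l\in H^i(P'_l)$, with images $x_l\in H^i(P_l)$, such that $\varphi(x'_l)=x_{l+1}$. Since $s-\varepsilon\geq j\gamma_n$, the map $E_n\to P_n$ factors through $p^{-\varepsilon}E_n$, and so $x_n=0$. The right arrows are injective, so descending induction gives $x_m=0$. But $x_m=p^sx$.

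(iv) This is clear if $\tau=1$. Suppose $\tau=0$. Replacing $E$ by some $p^\alpha E_l$, we may assume $\alpha=0$. The complex $\RG(E_\infty)$ is the derived $p$-completion of $\varinjlim\RG(E_l)$. By (i) and (iii), the kernel and cokernel of $H^i(E)\to\varinjlim H^i(E_l)$ are killed by a power of $p$. The group $H^i(E)$ is derived $p$-complete, so $\varinjlim H^i(E_l)$ is too. Thus $\varinjlim\RG(E_l)$ is already complete.
\end{proof}

\begin{thm}\label{ast}
Let $E$ be a crystal of level $m$, possibly modulo $p^N$. Let $V=V(E)$, and let $\iota:H^i(E)\to H^i(X_\eta,V)$ be the natural map.
\begin{enumerate}[(i)]
\item If $\alpha>(i+\tau)\theta_m$, the image of $\iota$ contains the image of $H^i(X_\eta,p^\alpha V)$.
\item If $X$ is affine and $0\leq\alpha<i\theta_m$, the image of $\iota$ is contained in the image of $H^i(X_\eta,p^\alpha V)$.
\item The kernel of $\iota$ is killed by $p^s$ for every integer $s>\max(i+\tau-1,0)\,\theta_m$.
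\end{enumerate}
\end{thm}
\begin{proof}
(i) Choose $\beta\in\Z[1/p]$ with $(i+\tau)\theta_m<\beta<\alpha$. By (\ref{generic}), a class which comes from $H^i(X_\eta,p^\alpha V)$ comes from $H^i(p^\beta E_\infty)$. We conclude by Proposition \ref{iterate} (iv) and (i).

(ii) Choose $n$ with $i\gamma_n\geq\alpha$ and apply Proposition \ref{iterate} (ii).

(iii) By (\ref{generic}), an element of the kernel vanishes in $H^i(p^{-\varepsilon}E_\infty)$ for every $\varepsilon>0$ in $\Z[1/p]$. Take $\varepsilon$ small and apply Proposition \ref{iterate} (iv) and (iii).
\end{proof}

\begin{rmq}
To see the link with Theorem \ref{LB}, take $X=\Spf\Or_K$, $E=B_0$ and $i=1$. Theorem \ref{bm} for $j=0$ gives $H^0(B_0/p)=\Or_K/p$, so $H^1(B_0)$ is torsion free. Suppose that $v(\sigma x-x)\geq\alpha>\frac1{p-1}$ for all $\sigma$. By (i), the class of the cocycle $\sigma\mapsto\sigma x-x$ comes from $H^1(B_0)$. It is a torsion class, so it vanishes by (iii). This means that $x\in K+\Or_C$.
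\end{rmq}

In degree zero the comparison is exact.

\begin{cor}\label{faithful}
The functor $E\mapsto V(E)$ is fully faithful on crystals of level $m$.
\end{cor}
\begin{proof}
Using internal homomorphisms, it suffices to show that $\iota:H^0(E)\to H^0(X_\eta,V(E))$ is bijective when $X=\Spf R$. It is injective by Theorem \ref{ast} (iii), because $H^0(E)$ is torsion free.

Let $W$ be the product of the completed localizations of $R$ at the minimal primes over $pR$. Let $O$ be the product of the rings of integers in the completed algebraic closures of their fraction fields. Then $R/p\to W/p$ is an injective localization, and $W\to O$ is a quasisyntomic cover. So $O\in\Ss$. For $S\in\Ss$, the maps
$$\Db_S/p\longrightarrow(\Db_S/p)\otimes_{R/p}W/p=\Db_{S\widehat\otimes_RW}/p\longrightarrow\Db_{S\widehat\otimes_RO}/p$$
are injective, by (a) and (c). Filtering by powers of $\Ar_m$, we see that $E(S)/p\to E(S\widehat\otimes_RO)/p$ is injective. Hence a global section of $E/p$ which vanishes on $O$ is zero.

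Now let $x\in H^0(X_\eta,V(E))$. By Theorem \ref{ast} (i), $px=\iota(y)$ for some $y$. Frobenius is bijective on $\Delta_O$, so $E(O)$ is the module of sections of $V(E)$ on $\Spa(O[1/p],O)$. Therefore $y$ is divisible by $p$ in $E(O)$, and hence in $H^0(E)$. We get $x=\iota(y/p)$.
\end{proof}

\section{Application to \textsc{Sen} theory.}
It remains to decide which bundles are realizations. We fix a level $m$ and an invertible ideal $\Br\subset B_m$ which is a crystal and satisfies $\Br^c=pB_m$ for some integer $c\geq1$. We put
$$\rho=\theta_m+\frac1c.$$
The theorems of the introduction correspond to $\Br=\Ar_m$, for which $c=p^m$ and $\rho=p\theta_m$. If $X$ lies over $\Or_K$ and $K$ has ramification index $e$, one may also take $m=0$ and $\Br=\pi B_0$. Then $\rho=\frac1{p-1}+\frac1e$.

\subsection{Torsion case.}
A \emph{cocycle} of a cosimplicial group is an element $g$ of degree $1$ with $d^2g\cdot d^0g=d^1g$. It is \emph{cohomologous} to the elements $d^1h\cdot g\cdot(d^0h)^{-1}$, for $h$ of degree $0$. The following lemma is a cosimplicial form of a standard obstruction argument (see \textsc{Goldman} and \textsc{Millson} \cite{gm}).

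\begin{lem}\label{gm}
Let $J$ and $J'$ be cosimplicial rings without unit. Suppose that each has a complete decreasing filtration by two-sided ideals, with $J=J_1$ and $J_kJ_l\subset J_{k+l}$, and likewise for $J'$. Let $f:J\to J'$ be a filtered morphism such that every $\gr_lf$ is surjective on $H^1$ and injective on $H^2$. Then every cocycle $g'$ of $1+J'$ is cohomologous to the image of a cocycle of $1+J$.
\end{lem}
\begin{proof}
Write $\partial$ for the additive differential. Suppose that $g\in1+J$ is a cocycle modulo $J_l$ and that $f(g)\equiv g'$ modulo $J'_l$. For $l=1$ we take $g=1$. Put $\omega=d^2g\cdot d^0g-d^1g\in J_l$. Associativity in degree $3$ gives $\partial\omega=0$ in $\gr_lJ$. In $\gr_lJ'$ we have $f(\omega)=\partial(f(g)-g')$. By injectivity on $H^2$, $\omega$ is a coboundary in $\gr_lJ$. So we can change $g$ by an element of $J_l$ to make it a cocycle modulo $J_{l+1}$.

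Then $f(g)-g'$ is an additive cocycle of $\gr_lJ'$. By surjectivity on $H^1$, it equals $f(z)+\partial y$, where $z$ is a cocycle of $\gr_lJ$. Subtract a lift of $z$ from $g$, and modify $g'$ by a lift of $h=1-y$. We now have $f(g)\equiv g'$ modulo $J'_{l+1}$. The successive corrections converge.
\end{proof}

\begin{prop}\label{descent}
Let $N\geq1$ be an integer. Let $a\leq M$ be elements of $\Z[1/p]$ with $a>\rho$ and $M>N+2\theta_m$. Let $g$ be a cocycle of $GL_r(B_\infty(S^\bullet)/p^M)$ with $g\equiv1$ modulo $p^a$. Then $g\bmod p^N$ is cohomologous to the image of a cocycle of $GL_r(B_m(S^\bullet)/p^N)$ which is congruent to $1$ modulo $\Br$.
\end{prop}
\begin{proof}
Choose $b\in\Z[1/p]$ with $\theta_m<b<a-1/c$. The quotient of a generator of $p^aB_\infty$ by a generator of $p^b\Br_\infty$ is topologically nilpotent, so it lies in the perfectoid ring $B_\infty$. Thus $g\equiv1$ modulo $p^b\Br_\infty$. Put $k=Nc$, so that $\Br^k=p^NB_m$. If $k=1$, then $g\equiv1$ modulo $p^N$ and there is nothing to prove. Suppose $k\geq2$.

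For $l\geq1$, let $t(l)=\min(l,2)$. For $n\geq m$, define ideals of $B_n$ by
$$L_{n,l}=p^{t(l)\gamma_n}\,\Br_n^l,\qquad L'_{n,l}=\Ny_n^{t(l)}L_{n,l}.$$
The function $t$ is nondecreasing and subadditive. So, as $l$ varies, both families are decreasing multiplicative filtrations. Each $L_{n,l}$ is a crystal of rank one, and
$$L_{n+1,l}=\Ar_{n+1}^{t(l)}\otimes\varphi^*L_{n,l}.$$
By Proposition \ref{step}, the fibre $\Phi_l$ of $\varphi:\RG(L'_{n,l})\to\RG(L_{n+1,l})$ lies in $D^{\geq t(l)+2}$. Hence $\Phi_l\in D^{\geq3}$ and $\Phi_{l+1}\in D^{\geq4}$ for all $l\geq1$. The fibre of the map on $l$-th graded pieces is the cone of $\Phi_{l+1}\to\Phi_l$, so it lies in $D^{\geq3}$. Lemma \ref{gm} therefore applies to the morphism of cosimplicial matrix rings
\begin{equation}\label{down}
\varphi:\mathrm{Mat}_r(L'_{n,1}/L'_{n,k})(S^\bullet)\longrightarrow\mathrm{Mat}_r(L_{n+1,1}/L_{n+1,k})(S^\bullet).
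\end{equation}

Since $B_\infty/p^M=\varinjlim B_n/p^M$, the cocycle $g$ comes, for large $n$, from a cocycle over $B_n/p^M$ which is congruent to $1$ modulo $p^b\Br_n$. We have $b>\gamma_n$ and $M>N+2\gamma_n$. So this gives a cocycle $g_n$ of $1+\mathrm{Mat}_r(L_{n,1}/L_{n,k})$.

If $n>m$, apply the lemma to (\ref{down}) with $n-1$ in place of $n$. It shows that $g_n$ is cohomologous to the image of a cocycle of $1+\mathrm{Mat}_r(L'_{n-1,1}/L'_{n-1,k})$. That cocycle maps to a cocycle $g_{n-1}$ of $1+\mathrm{Mat}_r(L_{n-1,1}/L_{n-1,k})$. All the ideals of index $k$ are contained in $(p^N)$, so $\varphi(g_{n-1})$ and $g_n$ are cohomologous in $GL_r(B_n(S^\bullet)/p^N)$. Repeat down to level $m$, where $L_{m,1}=\Br$ and $L_{m,k}=p^NB_m$.
\end{proof}

Bundles on the generic fibre give rise to such cocycles.

\begin{lem}\label{cocycle}
Let $0<a\leq M\leq\infty$, with $a\in\Z[1/p]$ and $M\in\Z[1/p]\cup\{\infty\}$, and put $p^\infty=0$. Let $V$ be a vector bundle of rank $r$ over $\Or^+/p^M$ which is trivial modulo $p^a$. For every small $\varepsilon>0$ in $\Z[1/p]$, the bundle $V/p^{M-\varepsilon}$ is defined by a cocycle of $GL_r(B_\infty(S^\bullet)/p^{M-\varepsilon})$ which is congruent to $1$ modulo $p^{a-\varepsilon}$.
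\end{lem}
\begin{proof}
Let $U=\ker(V\to V/p^a)$. Over $Y^0$, the map from $U$ to the corresponding sheaf for $(a-\varepsilon,M-\varepsilon)$ is isomorphic to multiplication on $U$ by a generator of $p^\varepsilon B_\infty$. The same holds for $p^a\Or^+/p^M$ and for $p^aB_\infty/p^M$ over each $Y^k$. So lowering $a$ and $M$ by any positive amount kills all almost zero classes.

The sheaf $U$ has a finite or complete filtration whose graded pieces are, over $Y^0$, of the form $(\Or^+/p^\beta)^r$ with $\beta\leq a$. By (\ref{almost}), $H^1(Y^0,U)$ is almost zero. After lowering $a$ and $M$, the given basis of $V/p^a$ therefore lifts to a basis of $V$ over $Y^0$. The descent datum of $V$ is then a cocycle with entries in $H^0(Y^1,\Or^+/p^M)$, congruent to $1$ modulo $p^a$. We use (\ref{almost}) twice more. After a second lowering, this matrix comes from $1+\mathrm{Mat}_r(p^aB_\infty(S^1)/p^M)$. After a third, the cocycle identity holds over $B_\infty(S^2)/p^M$.
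\end{proof}

\begin{thm}\label{torsion}
Let $V$ be a vector bundle over $\Or^+/p^M$ which is trivial modulo $p^a$, where $\rho<a\leq M$. Let $N$ be an integer with $1\leq N<M-2\theta_m$. Then $V/p^N\simeq V(E)$ for a crystal $E$ of level $m$ modulo $p^N$ which is trivial modulo $\Br$.
\end{thm}
\begin{proof}
We may lower $a$ and $M$ slightly without losing the strict inequalities. Apply Lemma \ref{cocycle} and then Proposition \ref{descent}. The resulting cocycle is a descent datum over $B_m(S^\bullet)/p^N$, hence a crystal.
\end{proof}

Theorem \ref{ast}, with $i=0$ and $\tau=1$, compares morphisms between torsion crystals with morphisms between their realizations. We shall need the following variant.

\begin{lem}\label{hom}
Let $E$ and $E'$ be crystals of level $m$ modulo $p^N$, with $N\geq2$. Let $f:E_\infty\to E'_\infty$ be a morphism of descent data on $S^\bullet$. Then $f\bmod p^{N-1}$ comes from a unique morphism $E/p^{N-1}\to E'/p^{N-1}$.
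\end{lem}
\begin{proof}
For any torsion crystal $F$, the map $H^0(F)\to H^0(F_\infty)$ is injective. This follows from Proposition \ref{iterate} (iv) and (iii), with $s=\varepsilon=0$, and it gives uniqueness. Now let $F=\mathcal{H}om(E,E')$. Since $\theta_m\leq1$, parts (iv) and (i) of the same proposition show that $pf$ is the image of some $f_1\in H^0(F)$. By injectivity for $F/p$, the section $f_1$ vanishes modulo $p$. So $f_1=pf_0$ with $f_0\in H^0(F/p^{N-1})$. As $B_\infty$ is $p$-torsion free, $f_0$ maps to $f\bmod p^{N-1}$.
\end{proof}

\subsection{Integral case.}
We can now prove Theorem \ref{main}, which is the case $\Br=\Ar_m$ of the next statement.

\begin{thm}\label{sen}
The realization functor is fully faithful on crystals of level $m$. Moreover:
\begin{enumerate}[(i)]
\item If a vector bundle $V$ over $\Or^+$ is locally trivial modulo $p^a$ for some $a>\rho$, then $V\simeq V(E)$ for a crystal $E$ of level $m$ which is locally trivial modulo $\Br$.
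\item If a crystal $E$ of level $m$ is locally trivial modulo $\Br$, then $V(E)$ is locally trivial modulo $p^a$ for every $a<\rho$.
\item For any crystal $E$ of level $m$, the bundle $V(E)$ is locally trivial modulo $p^a$ for every $a<\theta_m$.
\end{enumerate}
In particular, a bundle is the realization of a crystal of some level if and only if it is locally trivial modulo $p^a$ for some $a>0$.
\end{thm}
\begin{proof}
Full faithfulness is Corollary \ref{faithful}.

(i) By full faithfulness, crystals constructed on the members of an open cover glue. So we may assume that $V$ is trivial modulo $p^a$. Lemma \ref{cocycle}, with $M=\infty$, shows that $V$ comes from a free descent datum $\mathcal V$ over $B_\infty(S^\bullet)$, whose cocycle is congruent to $1$ modulo $p^{a'}$ for some $a'>\rho$. For each $N\geq2$, Proposition \ref{descent} gives a crystal $E^{(N)}$ of level $m$ modulo $p^N$, trivial modulo $\Br$, and an isomorphism
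$$u_N:E^{(N)}_\infty\simeq\mathcal V/p^N.$$
Apply Lemma \ref{hom} to $u_N^{-1}\circ(u_{N+1}\bmod p^N)$ and to its inverse. We obtain an isomorphism
$$E^{(N+1)}/p^{N-1}\simeq E^{(N)}/p^{N-1}$$
compatible with $u_N$ and $u_{N+1}$. Since $B_m$ is $p$-complete, $E=\varprojlim_NE^{(N)}/p^{N-1}$ is a crystal of level $m$. It is trivial modulo $\Br$, and the $u_N$ induce $E_\infty\simeq\mathcal V$.

(ii) We may assume that $X=\Spf R$ and that $E$ is trivial modulo $\Br$. We show by induction on $n\geq m$ that $E_n$ is trivial modulo $L=p^{\gamma_n}\Br_n$. The sheaf $LE_n/\Ny^1_nLE_n$ is the pullback of a vector bundle on $R/p$, so its $H^1$ vanishes. A global basis of $E_n/LE_n$ therefore lifts to a global basis of $E_n/\Ny^1_nLE_n$. Frobenius maps $\Ny^1_nL$ into $\Ar_{n+1}\varphi(L)=p^{\gamma_{n+1}}\Br_{n+1}$, which completes the induction. Thus $V(E)$ is trivial modulo $p^{\gamma_n+1/c}$ for all $n$, and these exponents tend to $\rho$.

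(iii) The sheaf $E/\Ny^1_mE$ comes from a vector bundle on the special fibre, so it is locally trivial. Applying $\varphi$, we see that $E_{m+1}$ is locally trivial modulo $\Ar_{m+1}$. Now use (ii) at level $m+1$ with $\Br=\Ar_{m+1}$, for which $\rho=p\theta_{m+1}=\theta_m$.

The last assertion follows from (i) and (iii), because $p\theta_m$ tends to $0$.
\end{proof}

\begin{cor}
Let $\mathbb L$ be a $\Z_p$-local system on $X_\eta$ which is constant modulo $p^2$, or modulo $8$ if $p=2$. Then $\mathbb L\otimes\Or^+$ is the realization of a unique Hodge--Tate crystal on $X$.
\end{cor}
\begin{proof}
Take $m=0$ and $\Br=pB_0$. Then $\rho=p/(p-1)$, which is less than $2$ if $p$ is odd and less than $3$ if $p=2$.
\end{proof}

\subsection{The case of $\Or_K$ and optimality.}
For $X=\Spf\Or_K$, a continuous semilinear representation of $G$ on a finite free $\Or_C$-module is a descent datum along $\Spa C\to X_\eta$. So it defines a vector bundle over $\Or^+$. Every realization is of this form, because $\Or_C\in\Ss$.

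\begin{cor}
Let $\Lambda$ be such a representation. It comes from a crystal of finite level on $\Or_K$ if and only if $\Lambda/\mathfrak m_C\Lambda$ has a $G$-invariant basis. If $\Lambda/p^a$ has an invariant basis for some $a>p\theta_m$, then $\Lambda$ comes from a unique crystal of level $m$.
\end{cor}
\begin{proof}
By compactness, a continuous cocycle which is congruent to $1$ modulo $\mathfrak m_C$ is congruent to $1$ modulo $p^a$ for some $a>0$. Apply Theorem \ref{sen}.
\end{proof}

\begin{prop}\label{optimal}
For each $m\geq0$, Theorem \ref{main} becomes false if the condition $a>p\theta_m$ is replaced by $a\geq p\theta_m$. For $m=0$, there is even a line bundle, trivial modulo $p^{p/(p-1)}$, which comes from no Hodge--Tate crystal.
\end{prop}
\begin{proof}
Suppose first that $m\geq1$. Take $X=\Spf\Z_p$ and $E=\Ar_m$. Its realization is $p^{1/p^m}\Or_C$. The group $G$ acts on the basis $p^{1/p^m}$ through $p^m$-th roots of unity, and $v(\zeta_{p^m}-1)=p\theta_m$. So $V(E)$ is trivial modulo $p^{p\theta_m}$. On the other hand, $E/\Ar_mE=\Db\{1\}/p$ has no nonzero global section (\cite[\S2.1]{bm}). By full faithfulness, $V(E)$ is not the realization of a crystal of level $m$ which is trivial modulo $(p,I)$.

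For $m=0$, take $X=\Spf W(\F_{p^2})$. The representation $\Or_C\{1\}=I/I^2$ has the basis $d=p-[p^\flat]$. We have $\sigma d-d=-[p^\flat]([\epsilon_\sigma]-1)$, where $\epsilon_\sigma$ is a compatible system of $p$-power roots of unity beginning with $1$. The image of $([\epsilon_\sigma]-1)/d$ in $\Or_C$ is divisible by $\zeta_p-1$. So the cocycle $z_\sigma$ of $\Or_C\{1\}$ satisfies $v(z_\sigma-1)\geq p/(p-1)$.

For $s\in W(\F_{p^2})$, the cocycle $\exp(s\log z_\sigma)$ satisfies the same inequality. Since $C\{1\}\simeq C(1)$, the representation that it defines has Sen weight $s$. But the realization of a Hodge--Tate crystal on an unramified base has Sen weights which reduce to elements of $\F_p$ (\cite[\S3.5 and \S3.9]{bl}, \cite{gmw}). It suffices to choose $s$ with reduction outside $\F_p$.
\end{proof}

\begin{rmq}
The last obstruction disappears after Nygaard completion. Let $\widehat B_m=\varprojlim_lB_m/\Ny^l_m$. By Proposition \ref{step}, Lemma \ref{gm} applies to matrices over the filtrations $(\widehat\Ny^l_m)_{l\geq1}$ and $(\Ar_{m+1}^l)_{l\geq1}$. Hence a crystal of level $m+1$ which is trivial modulo $(p,I)$ is defined by a cocycle over $\widehat B_m$. In particular, a bundle which is trivial modulo $p^a$ for some $a>\frac1{p-1}$ is defined over the Nygaard completion of $\Db$.
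\end{rmq}

\begin{rmq}
We do not know whether the loss $2\theta_m$ in Theorem \ref{torsion} is optimal. By Theorem \ref{sen} (iii), crystals on $X$ itself cannot describe a bundle which is not locally trivial modulo any positive power of $p$. Over $\Or_K$, these are the lattices on whose reduction inertia acts non-trivially. The theorem applies to them after a finite extension of $K$.
\end{rmq}

\end{document}
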